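\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\paragraph}[1]{\par\medskip\noindent\textbf{#1}\hspace{1ex}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cH}{\mathcal H}
\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Heat Kernels on Polycyclic Covers]{Long Time Asymptotics of Heat Kernels on Polycyclic Covers of Manifolds with Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a cover of a compact manifold with polycyclic deck group of exponential growth, the heat kernel is known to lie between two functions of the form $\exp(-\lambda_0t-ct^{1/3})$. We prove that there is a sharp constant $c$, and compute it for every such group and every metric, under mixed Dirichlet and Neumann conditions. It is the value of a Faber--Krahn problem for polytopes built from the weights and commutators of the group. The same formula holds for symmetric random walks with finite second moment. When the deck group is a hyperbolic extension $\Z^d\rtimes\Z$ we obtain an asymptotic equivalent of the kernel, with prefactor $t^{1/6}$. This includes every metric on a closed Sol $3$-manifold.
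\end{abstract}
\maketitle

\section{Introduction.}

Let $\hat M$ be a regular cover of a compact Riemannian manifold $M$, possibly with boundary, whose deck group is solvable and grows exponentially. This paper is about two questions.
\begin{enumerate}
\item At what rate does the heat kernel on $\hat M$ decay, and how does the rate depend on the group, the metric and the boundary conditions?
\item Does the kernel have an asymptotic equivalent, as it does on abelian covers?
\end{enumerate}
Theorem~\ref{t:rate} answers the first question for all polycyclic groups. Theorem~\ref{t:exact} answers the second for the fundamental groups of Anosov torus bundles. We begin with what was known about each.

\subsection{The Rate of Decay on Polycyclic Covers.}

The long time asymptotics of the heat kernel $\hat H$ on abelian covers of closed manifolds are due to Lott~\cite{Lot92} and Kotani--Sunada~\cite{KS00}. Geng and Iyer~\cite{GI18} allowed mixed boundary conditions. They showed that the kernel is of order $t^{-k/2}e^{-\lambda_0t}$, where $k$ is the rank of the deck group and $\lambda_0$ is the principal eigenvalue of $M$, and they pointed to non-abelian covers as a much harder problem. Precise results exist for groups of polynomial growth~\cite{Ale02,Kat26}, and in the hyperbolic setting~\cite{Gou14,LL21}. In these cases the correction to the exponential rate is a power of $t$.

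Polycyclic groups of exponential growth behave differently. (Up to finite index, polycyclic groups are the lattices in simply connected solvable Lie groups.) Their return probabilities were bounded above by Varopoulos~\cite{Var91} and Hebisch--Saloff-Coste~\cite{HSC93}, and below by Alexopoulos~\cite{Ale92}. For covers of closed manifolds these bounds read~\cite{PSC00}
\begin{equation}\label{e:rough}
 \exp(-c_1t^{1/3})\le \hat H(t,x,x)\le \exp(-c_2t^{1/3})\qquad\text{for large }t.
\end{equation}
They have since been extended to wider classes of groups~\cite{PSC03,Tes13} and to spectral distributions~\cite{BPS12}. The methods involved lose constant factors in the exponent. Sharp constants are available for wreath products, where one can use the Donsker--Varadhan theorem on the range of a random walk~\cite{DV79}. We know of no corresponding result for polycyclic groups.

We prove that
\begin{equation*}
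 \lim_{t\to\infty}t^{-1/3}\log\bigl(e^{\lambda_0t}\hat H(t,x,x)\bigr)=-\inf_y\bigl(\lambda(y)+\Phi(y)\bigr).
\end{equation*}
Here $y$ parametrizes a family of polytopes. The term $\lambda(y)$ is a Dirichlet eigenvalue, and is the cost of keeping the abelianized winding of Brownian motion inside a large copy of the polytope. The term $\Phi(y)$ is piecewise linear, and measures the number of group elements that such a confined path can reach. The metric and the boundary conditions enter the limit only through the quadratic form $\mathcal I$ of~\cite{GI18}.

The upper bound is the harder half. One must show that a path spreads over nearly all the elements it can reach, which in a lattice is an arithmetic problem. In a Lie group it reduces to estimating a Jacobian. Our main step (Lemma~\ref{l:transfer}) passes from the lattice to the Lie group while losing only a factor $1+\epsilon$ in the directions that matter.

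\subsection{Exact Asymptotics on Anosov Covers.}

For a particular walk on the lamplighter group, Revelle~\cite{Rev03} found the equivalent $Cn^{1/6}\exp(-cn^{1/3})$ by explicit computation. We prove that an equivalent of this form holds for every metric when the deck group is $\Z^d\rtimes_A\Z$ with $A$ hyperbolic:
\begin{equation*}
 \hat H(t,x,x')\sim C\phi_0(x)\phi_0(x')\,t^{1/6}\exp\Bigl(-\lambda_0t-3\bigl(\tfrac14\pi^2\sigma h^2t\bigr)^{1/3}\Bigr).
\end{equation*}
Here $\phi_0$ is the principal eigenfunction of $M$, $h$ is the topological entropy of $A$, and $\sigma$ is an effective diffusivity.

As in~\cite{Lot92,KS00,GI18}, we decompose the Laplacian into twisted Laplacians. These now live on a non-compact cylinder, along which the twist follows an orbit of an Anosov map. Small eigenvalues come from long visits of this orbit to a neighborhood of the trivial character. This is the mechanism of Lifshitz tails~\cite{PF92}. To obtain an equivalent we need the effective length of each visit up to an error $o(1)$, and we find it by solving a scattering problem at each end.

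\subsection{The Remaining Cases.}

For general polycyclic groups our result is logarithmic. We do not determine the prefactor outside the setting of Theorem~\ref{t:exact}, and we do not treat solvable groups that are not virtually polycyclic.

\paragraph{Plan of this paper.}
Sections~\ref{s:rate} and~\ref{s:exact} state the results and define the constants in them. The corresponding proofs occupy Sections~\ref{s:pfrate} and~\ref{s:pfexact}.

\section{The Rate of Decay of the Heat Kernel on Polycyclic Covers.}\label{s:rate}

Throughout, $M$ is a compact connected Riemannian manifold with smooth, possibly empty, boundary, and $\hat M$ is a connected regular cover with deck group $G$. Each component of $\partial M$ carries either the Dirichlet or the Neumann condition. We lift these conditions to $\hat M$, and write $\hat H$ for the kernel of $e^{t\Delta}$ there. The principal eigenvalue of $-\Delta$ on $M$ is $\lambda_0$. Its positive, $L^2$ normalized eigenfunction is $\phi_0$, which we also regard as a function on $\hat M$.

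\begin{theorem}\label{t:rate}
Suppose $G$ is virtually polycyclic of exponential growth, and let $\Lambda\in(0,\infty)$ be the constant in~\eqref{e:Lambda} below. Then
\begin{equation*}
 \lim_{t\to\infty}t^{-1/3}\log\bigl(e^{\lambda_0t}\hat H(t,x,x')\bigr)=-3(\Lambda/4)^{1/3},
\end{equation*}
locally uniformly for $x,x'$ in the interior of $\hat M$.
\end{theorem}

To define $\Lambda$ we choose a finite index subgroup $\Gamma=NQ$ of $G$ such that:
\begin{enumerate}
\item[(a)] $N$ is normal in $\Gamma$, torsion free and nilpotent, and $Q$ is nilpotent;
\item[(b)] $\Gamma/N\cong\Z^k$, and every homomorphism $\Gamma\to\R$ vanishes on $N$;
\item[(c)] the Zariski closure of $\Ad(Q)\subseteq GL(\fn)$ is connected.
\end{enumerate}
Here $\fn$ is the Lie algebra of the Malcev completion $N_\R$ of $N$, and $\Ad$ is induced by conjugation. Such a subgroup exists by two classical facts~\cite[Chapters 1--3]{Seg83}. First, $G$ has a torsion free polycyclic subgroup $\Gamma_1$ of finite index for which $N=[\Gamma_1,\Gamma_1]$ is nilpotent. We take one with the largest possible first Betti number. Second, $\Gamma_1$ has a nilpotent subgroup $Q$ such that $NQ$ has finite index. Replacing $Q$ by a finite index subgroup gives (b) and (c). We now replace $M$ by $\hat M/\Gamma$ and renormalize $\phi_0$. This changes neither $\hat H$ nor $\lambda_0$.

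Let $V=(\Gamma/N)\otimes\R$, and let $\bar g\in V$ denote the image of $g\in\Gamma$. For $\alpha\in V^*$ put
\begin{equation}\label{e:sigma}
 \sigma(\alpha)=\min\Bigl\{\int_M|d\xi|^2\phi_0^2 \Bigm| \xi\in C^\infty(\hat M),\ \xi(gx)=\xi(x)+\alpha(\bar g)\Bigr\}.
\end{equation}
This positive definite quadratic form is $\mathcal I/8\pi^2$ in the notation of~\cite{GI18}. The minimizer solves $\operatorname{div}(\phi_0^2\nabla\xi)=0$ with no flux through the boundary. It is smooth up to the boundary: in that notation its differential is $\omega+d(g_\omega/2\pi\phi_0)$, and the quotient is smooth by Hopf's lemma.

By (c), the Zariski closure of $\Ad(Q)$ is the product of a torus and a unipotent group. So $\fn\otimes\C$ is a direct sum of subspaces on which $\Ad(q)$ is a scalar $\chi(\bar q)$ times a unipotent map. Each of these characters $\chi$ of $\Z^k$ is trivial or has infinite image. Grouping them according to their \emph{weight} $\alpha=\log|\chi|\in V^*$ gives a real decomposition $\fn=\bigoplus\fn_\alpha$. With $n=\dim\fn$, and $|q|$ the word length in $Q$, we have
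\begin{equation}\label{e:weights}
 \|\Ad(q)|_{\fn_\alpha}\|\le C(1+|q|)^ne^{\alpha(\bar q)},\qquad
 [\fn_\alpha,\fn_\beta]\subseteq\fn_{\alpha+\beta},\qquad
 \sum_\alpha(\dim\fn_\alpha)\,\alpha=0.
\end{equation}
The last identity holds because conjugation preserves the lattice $N$. Let $\cW$ be the set of non-zero weights. If it were empty, Kronecker's theorem would make every $\chi$ trivial and $\Gamma$ nilpotent. Hence $\cW\ne\emptyset$.

For $y\in\R^{\cW}$ define
\begin{equation*}
 D_y=\{v\in V\mid \alpha(v)<y_\alpha\text{ for all }\alpha\in\cW\},\qquad
 \lambda(y)=\inf_{\psi\in C_c^\infty(D_y)}\frac{\int\sigma(d\psi)}{\int\psi^2}.
\end{equation*}
Fix a basis $\mathcal X$ of $\fn$ adapted to the decomposition. A \emph{bracket} is an expression $Z=[X_1,[X_2,\dots,[X_{l-1},X_l]\dots]]$ with non-zero value, where $l\ge1$ and $X_i\in\mathcal X\cap\fn_{\alpha_i}$. Necessarily $l\le n$. Put $y(Z)=y_{\alpha_1}+\dots+y_{\alpha_l}$, with the convention $y_0=0$, and define
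\begin{gather}
 \Phi(y)=\max\Bigl\{\sum_{i=1}^ny(Z_i)\Bigm| Z_1,\dots,Z_n\text{ are brackets forming a basis of }\fn\Bigr\},\notag\\
 \Lambda=\inf\bigl\{\lambda(y)\Phi(y)^2\bigm| y\in(0,\infty)^{\cW}\bigr\}.\label{e:Lambda}
\end{gather}

By scaling, $3(\Lambda/4)^{1/3}=\inf_{y>0}(\lambda(y)+\Phi(y))$. Replacing each $y_\alpha$ by $y_\alpha+\alpha(v)$ translates $D_y$ by $v$, and by~\eqref{e:weights} does not change $\Phi(y)$. Therefore $\Phi(y)>0$ and $\lambda(y)\Phi(y)^2\ge\Lambda$ whenever $D_y\ne\emptyset$. Using the basis $\mathcal X$ itself shows that
\begin{equation*}
 \Phi(y)\ge\Phi_1(y):=\sum_\alpha(\dim\fn_\alpha)\,y_\alpha.
\end{equation*}
Together with~\eqref{e:weights}, this confines $D_y$ to a slab of width $C\Phi(y)$, and so $\Lambda>0$.

The result has a discrete counterpart.

\begin{theorem}\label{t:walk}
Let $G$ be as in Theorem~\ref{t:rate}. Let $\mu$ be a symmetric probability measure on $G$, with generating support and finite second moment. Define $\Lambda$ by~\eqref{e:Lambda} using
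\begin{equation*}
 \sigma(\alpha)=\min_\xi\frac1{2[G:\Gamma]}\sum_{x\in\Gamma\backslash G}\sum_{g\in G}\mu(g)\bigl(\xi(xg)-\xi(x)\bigr)^2,
\end{equation*}
where $\xi\colon G\to\R$ is equivariant as in~\eqref{e:sigma}. Then $\log\mu^{*j}(e)\sim-3(\Lambda j/4)^{1/3}$ as $j\to\infty$ along even integers.
\end{theorem}

Here are some cases in which $\Lambda$ can be evaluated.

\begin{remark}[Abelian $N$]
In this case $\Phi=\Phi_1$. For $\Z^d\rtimes_A\Z$, where no eigenvalue of $A$ is a root of unity, $D_y$ is an interval and $\Lambda=\pi^2\sigma h^2$. Here $h$ is the logarithmic Mahler measure of $A$, and $\sigma$ is evaluated on the projection to $\Z$. For $\Z^3\rtimes\Z^2$, built from the units of a totally real cubic field, there are three weights. Then $\Lambda$ is the principal Dirichlet eigenvalue of the triangle $\{\alpha_1,\alpha_2,\alpha_3<1/3\}$.
\end{remark}

\begin{remark}[The effect of commutators]
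Let $N$ be the Heisenberg group, and let $\Z$ act on $\fn$ with eigenvalues $e^{h},e^{-h},1$. The maximum defining $\Phi$ is attained at the basis $X,Y,[X,Y]$, and $\Lambda=4\pi^2\sigma h^2$. This is four times the value that the eigenvalues alone would suggest.
\end{remark}

\section{Exact Asymptotics of the Heat Kernel on Anosov Covers.}\label{s:exact}

Now let $G=\Z^d\rtimes_A\Z$, where $d\ge2$ and $A\in GL_d(\Z)$ has no eigenvalue of modulus one. Let $h$ be the sum of $\log|\zeta|$ over the eigenvalues $\zeta$ of $A$ with $|\zeta|>1$. Let $\sigma$ be the number~\eqref{e:sigma} associated to the projection $G\to\Z$.

\begin{theorem}\label{t:exact}
Let $\kappa\in(0,\infty)$ be the constant in~\eqref{e:kappa} below. As $t\to\infty$,
\begin{equation*}
 e^{\lambda_0t}\hat H(t,x,x')\sim\kappa\,\phi_0(x)\phi_0(x')\Bigl(\frac{2\pi}{3h}\Bigr)^{1/2}\Bigl(\frac{2\pi^2\sigma t}{h}\Bigr)^{1/6}\exp\Bigl(-3\Bigl(\frac{\pi^2\sigma h^2t}4\Bigr)^{1/3}\Bigr),
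\end{equation*}
locally uniformly for $x,x'$ in the interior of $\hat M$.
\end{theorem}

The constant $\kappa$ comes from the cylinder $X=\hat M/\Z^d$, with the measure $dm=\phi_0^2\,dx$. Let $\tau$ generate the factor $\Z$. The minimizer in~\eqref{e:sigma} is a proper function $\xi$ on $X$ with $\xi\circ\tau=\xi+1$. After adding a constant, the integers are regular values of $\xi$ and of $\xi|_{\partial X}$. Each of these level sets carries flux $\sigma$, so
\begin{equation*}
 u_p(f)=\frac1\sigma\int_{\{\xi=p\}}f\,|\nabla\xi|\,\phi_0^2\,dS,\qquad p\in\Z,
\end{equation*}
is an average of $f$. We identify an interval $I$ with the slab $\xi^{-1}(I)$.

Using a partition of unity, choose a smooth $\eta\colon\hat M\to\R^d$ with $\eta(\tau x)=A\eta(x)$, and $\eta(zx)=\eta(x)+z$ for $z\in\Z^d$. For $\theta\in\R^d$ the form $a_\theta=2\pi\,\theta\cdot d\eta$ descends to $X$, and $\tau^*a_\theta=a_{B\theta}$, where $B=A^{T}$. Put
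\begin{equation*}
 \cE^\theta_I(f)=\int_I|df+ia_\theta f|^2\,dm.
\end{equation*}
Let $\R^d=E^u\oplus E^s$ be the unstable and stable splitting of $B$. For non-zero $v\in E^u$ and $w\in E^s$ define
\begin{equation}\label{e:walls}
\begin{aligned}
 x_+(v)&=\lim_{p\to-\infty}\Bigl(p+\sup_f\frac{\sigma|u_p(f)|^2}{\cE^v_{[p,\infty)}(f)}\Bigr),\\
 x_-(w)&=\lim_{p\to+\infty}\Bigl(p-\sup_f\frac{\sigma|u_p(f)|^2}{\cE^w_{(-\infty,p]}(f)}\Bigr),
\end{aligned}
\end{equation}
where $f$ has bounded support. Lemma~\ref{l:walls} shows that these limits exist. Seen from far to the left, the twist $a_v$ acts like a Dirichlet wall at $\xi=x_+(v)$.

Translating by $\tau$ gives $x_+(Bv)=x_+(v)-1$ and $x_-(Bw)=x_-(w)-1$. Normalize Lebesgue measures so that $dv\,dw=d\theta$. Then $e^{hx_+}dv$ and $e^{-hx_-}dw$ are $B$-invariant, and we set
\begin{equation}\label{e:kappa}
 \kappa=\int_{(E^u\setminus\{0\})/B}e^{hx_+(v)}\,dv\int_{(E^s\setminus\{0\})/B}e^{-hx_-(w)}\,dw.
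\end{equation}

\begin{remark}[Sol manifolds]
A closed $3$-manifold admitting Sol geometry is finitely covered by an Anosov torus bundle. So the theorem applies to its universal cover, for any metric on the manifold. For the homogeneous metric $e^{2z}dx^2+e^{-2z}dy^2+dz^2$ we have $\sigma h^2=1$. The extremal function at frequency $k$ is then the Bessel function $K_0(|k|e^z)$, which puts the wall at $z=\log(2e^{-\gamma}/|k|)$, with $\gamma$ Euler's constant. The theorem becomes
\begin{equation*}
 \hat H(t,x,x')\sim\frac{4e^{-2\gamma}}{\pi^2}\Bigl(\frac{2\pi}3\Bigr)^{1/2}(2\pi^2t)^{1/6}\exp\bigl(-3(\pi^2t/4)^{1/3}\bigr).
\end{equation*}
\end{remark}

\begin{remark}[Non-abelian winding]
Let $H$ be the heat kernel of $M$, and let $x$ lie above the interior point $o\in M$. A Brownian loop of duration $2t$ based at $o$ has class $g\in G$ with probability $\hat H(t,x,gx)/H(t,o,o)$. Since $H(t,o,o)\sim e^{-\lambda_0t}\phi_0(o)^2$, Theorem~\ref{t:exact} is a local limit theorem for this winding, without abelianization.
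\end{remark}

\section{Proof of the Decay Rate (Theorems~\ref{t:rate} and~\ref{t:walk}).}\label{s:pfrate}

We work with spectral distributions, since these can be compared between different spaces with little loss. The letters $c,C$ denote positive constants that may change from line to line.

\paragraph{Plan of this section.}
Section~\ref{s:spectral} reduces the problem to a trace. In Section~\ref{s:reduction} we deduce both theorems from two bounds for finitely supported walks. The lower bound is proved in Section~\ref{s:lower}. The upper bound is proved in Section~\ref{s:upper}, using three lemmas established in Sections~\ref{s:transfer}--\ref{s:rich}.

\subsection{The Spectral Distribution.}\label{s:spectral}

Nothing in this subsection uses the structure of the deck group. The kernel
\begin{equation*}
 p_t(x,x')=\frac{e^{\lambda_0t}\hat H(t,x,x')}{\phi_0(x)\phi_0(x')}
\end{equation*}
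defines a symmetric Markov semigroup $P_t=e^{-t\mathcal A}$ on $L^2(\hat M,m)$, where $dm=\phi_0^2\,dx$. Its Dirichlet form is $\cE(f)=\int|df|^2dm$. Near the Dirichlet boundary, $\phi_0$ is comparable to the distance to that boundary. We use the standard Rellich and Poincar\'e inequalities for this weight on compact connected domains with corners.

Let $\cF$ be a bounded fundamental domain, so that $m(\cF)=1$. Let $\cN(\lambda)$ be the trace over $\cF$ of the spectral projection $1_{[0,\lambda]}(\mathcal A)$, and put
\begin{equation*}
 Z(t)=\int_{\cF}p_t(x,x)\,dm=\int e^{-t\lambda}\,d\cN(\lambda).
\end{equation*}
We use two known facts. The first is the \emph{variational principle}: $\cN(\lambda)$ is the largest von Neumann dimension of a closed invariant subspace on which $\cE(f)\le\lambda\|f\|^2$, and this dimension is preserved by bounded equivariant maps that are bounded below~\cite[Chapters 1--2]{Luc02}. The second is de Bruijn's Tauberian theorem~\cite[\S4.12]{BGT87}: for $\Lambda>0$,
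\begin{equation}\label{e:tauber}
 \log\cN(\lambda)\sim-\sqrt{\Lambda/\lambda}\ \ (\lambda\to0)\iff\log Z(t)\sim-3(\Lambda t/4)^{1/3}\ \ (t\to\infty).
\end{equation}

The next lemma is a version of Avez's ratio limit theorem~\cite{Ave73}.

\begin{lemma}\label{l:ratio}
If $\cN(\lambda)>0$ for all $\lambda>0$, then $p_t(x,x')/Z(t)\to1$ locally uniformly in the interior.
\end{lemma}

\begin{proof}
The hypothesis gives $\int\lambda^je^{-t\lambda}d\cN=o(Z(t))$ for every $j\ge1$. Consider the $L^2(m)$-valued function $F(x)=p_{t/2}(x,\cdot)$. The integral of $\|F\|^2$ over $\cF$ is $Z(t)$, while those of $\|dF\|^2$ and $\|\mathcal A^jF\|^2$ are $o(Z(t))$. Let $F_0$ be the mean of $F$ over a large compact connected domain containing $\cF$. The Poincar\'e inequality shows that $\|F_0\|^2\sim Z(t)$. Combined with interior elliptic estimates, it also gives $\|F(x)-F_0\|^2=o(Z(t))$ locally uniformly inside this domain. Finally, $p_t(x,x')=\langle F(x),F(x')\rangle$.
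\end{proof}

\subsection{Reduction to Finitely Supported Walks.}\label{s:reduction}

Write $R_gf(x)=f(xg)$. For a finite symmetric measure $\mu$ on $\Gamma$ put
\begin{equation*}
 \cE_\mu(f)=\frac12\sum_g\mu(g)\|R_gf-f\|^2,\qquad\sigma_\mu(\alpha)=\frac12\sum_g\mu(g)\alpha(\bar g)^2.
\end{equation*}
Let $\cN_\mu$ and $Z_\mu$ be the spectral distribution and the heat trace of $\cE_\mu$ on $\ell^2(\Gamma)$. Thus $Z_\mu(t)$ is the return probability of the continuous time walk with jump rates $\mu$. Let $\Lambda_\mu$ be the constant~\eqref{e:Lambda} for $\sigma_\mu$. Note that $\Lambda$ is monotone in $\sigma$ and homogeneous of degree one, hence continuous on positive definite forms.

In the next two lemmas, $\mu$ is symmetric with finite generating support.

\begin{lemma}[Lower bound]\label{l:lower}
For every $y\in(0,\infty)^{\cW}$,
\[\liminf_{t\to\infty}t^{-1/3}\log Z_\mu(t)\ge-\lambda(y)-\Phi(y),\]
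where $\lambda(y)$ is computed from $\sigma_\mu$.
\end{lemma}

\begin{lemma}[Upper bound]\label{l:upper}
We have $\limsup_{L\to\infty}L^{-1}\log\cN_\mu(L^{-2})\le-\sqrt{\Lambda_\mu}$.
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{t:rate} and~\ref{t:walk}]
Insert Lemma~\ref{l:upper} into $Z_\mu(t)=\int te^{-t\lambda}\cN_\mu(\lambda)\,d\lambda$. The resulting upper bound matches Lemma~\ref{l:lower}, so~\eqref{e:tauber} gives
\begin{equation}\label{e:Nmu}
 \log\cN_\mu(\lambda)\sim-\sqrt{\Lambda_\mu/\lambda}.
\end{equation}
This extends to generating measures with finite second moment. Indeed, let $\Sigma$ be a finite symmetric generating set, let $\mu'$ be the restriction of $\mu$ to the ball of radius $r$, and let $\mu''=\mu'+1_\Sigma\sum_{|g|>r}|g|^2\mu(g)$. Then $\cE_{\mu'}\le\cE_\mu\le\cE_{\mu''}$, and both $\sigma_{\mu'}$ and $\sigma_{\mu''}$ tend to $\sigma_\mu$ as $r\to\infty$.

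To pass to $\hat M$, let $J\colon\ell^2(\Gamma)\to L^2(m)$ be the isometry with $J\delta_g=1_{g\cF}$, and put $\mu_T(g)=\langle1_{\cF},P_T1_{g\cF}\rangle$. This is a symmetric probability measure with full support, and it has Gaussian tails by the Davies--Gaffney bound. Moreover,
\begin{equation*}
 \cE_{\mu_T}(u)=\langle Ju,(1-P_T)Ju\rangle.
\end{equation*}
The minimizer $\xi$ in~\eqref{e:sigma} is a martingale along the diffusion. If the diffusion starts from $m|_{\cF}$, its projection to $M$ is stationary, so the increment of $\xi$ over time $T$ has variance $2T\sigma(\alpha)$. Since $\xi$ is bounded on $\cF$, it follows that $\sigma_{\mu_T}/T\to\sigma$, and hence $\Lambda_{\mu_T}/T\to\Lambda$.

The Poincar\'e inequality gives $\|f-JJ^*f\|\le C\cE(f)^{1/2}$. As $1-P_T\le\min(1,T\mathcal A)$, we obtain
\begin{equation*}
 \cE_{\mu_T}(J^*f)\le(\sqrt T+C)^2\cE(f),\qquad\|J^*f\|^2\ge\|f\|^2-C^2\cE(f).
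\end{equation*}
In the other direction, the inequality $T\lambda e^{-T\lambda}\le1-e^{-T\lambda}$ gives
\begin{equation*}
 \cE(P_{T/2}Ju)\le T^{-1}\cE_{\mu_T}(u),\qquad\|P_{T/2}Ju\|^2=\|u\|^2-\cE_{\mu_T}(u).
\end{equation*}
For small $\lambda$ the variational principle now yields
\begin{equation*}
 \cN(\lambda)\le\cN_{\mu_T}\Bigl(\frac{(\sqrt T+C)^2\lambda}{1-C^2\lambda}\Bigr),\qquad
 \cN_{\mu_T}(\lambda)\le\cN\Bigl(\frac\lambda{T(1-\lambda)}\Bigr).
\end{equation*}
Apply~\eqref{e:Nmu} and let $T\to\infty$. This gives the left side of~\eqref{e:tauber}, and Theorem~\ref{t:rate} follows from Lemma~\ref{l:ratio}.

For Theorem~\ref{t:walk}, repeat the last two paragraphs with $G$ in place of $\hat M$. Take for $m$ the counting measure divided by $[G:\Gamma]$, and for $P_t$ the continuous time walk. This determines the spectral measure of the Markov operator near $1$, and so the logarithmic asymptotics of its moments over $[0,1]$. Since odd moments are non-negative, the $2j$-th moment over $[-1,0]$ is at most the $(2j-1)$-th moment over $[0,1]$. The theorem follows.
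\end{proof}

\subsection{Counting Confined Paths (Proof of Lemma~\ref{l:lower}).}\label{s:lower}

This is the confinement argument of~\cite{Ale92}, with an exact count of the endpoints.

\begin{proof}[Proof of Lemma~\ref{l:lower}]
Let $t=L^3$. Choose $\psi\in C_c^\infty(D_y)$ with Rayleigh quotient less than $\lambda(y)+\epsilon$. For large $L$, the function $\psi_L=\psi(\cdot/L)$ has Rayleigh quotient less than $(\lambda(y)+\epsilon)L^{-2}$ for the projected walk on $\Z^k$. If $P'_s$ is the semigroup of this walk killed outside $LD_y$, Jensen's inequality gives
\begin{equation*}
 \langle\psi_L,P'_{t/2}\psi_L\rangle\ge e^{-L(\lambda(y)+\epsilon)/2}\|\psi_L\|_2^2.
\end{equation*}
Since $\|\psi_L\|_1\|\psi_L\|_\infty\le C\|\psi_L\|_2^2$, from some starting point the walk survives until time $t/2$ with probability at least $ce^{-L(\lambda(y)+\epsilon)/2}$. Translate $D_y$ so that this point is $0$. This keeps $y$ positive and changes neither $\lambda(y)$ nor $\Phi(y)$. We may also require that there are at most $L^4$ jumps, since this fails with probability $O(e^{-L^2})$.

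We count the possible endpoints of such paths in $\Gamma$. Write each element of the support of $\mu$ as an element of $N$ times an element of $Q$. The endpoint then has the form $\prod_j\exp(Y_j)\cdot q$, with at most $L^4$ factors. Here $|q|\le CL^4$, which leaves at most $L^C$ choices for $q$, as $Q$ is nilpotent. By~\eqref{e:weights}, the $\fn_\alpha$ component of each $Y_j$ has norm at most $L^Ce^{Ly_\alpha}$.

Select a basis of brackets $Z_1,\dots,Z_n$ greedily, in decreasing order of $y(Z)$. Every bracket $Z$ is then a combination of those $Z_i$ with $y(Z_i)\ge y(Z)$. Let $\Omega\subseteq N_\R$ be a bounded fundamental domain for $N$. By the Campbell--Hausdorff formula,
\begin{equation*}
 \prod_j\exp(Y_j)\cdot\Omega\subseteq\exp\Bigl\{\sum_is_iZ_i\Bigm||s_i|\le L^Ce^{Ly(Z_i)}\Bigr\}.
\end{equation*}
The right side has volume at most $L^Ce^{L\Phi(y)}$, and the $N$-translates of $\Omega$ are disjoint. So the set $F$ of endpoints has at most $L^Ce^{L\Phi(y)}$ elements. If $\pi_s$ denotes the law of the walk at time $s$, then $Z_\mu(t)=\|\pi_{t/2}\|_2^2\ge\pi_{t/2}(F)^2/|F|$, which proves the lemma.
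\end{proof}

\subsection{The Upper Bound (Proof of Lemma~\ref{l:upper}).}\label{s:upper}

Let $S=\Gamma N_\R$ be the Lie group obtained from $N_\R\rtimes\Gamma$ by identifying the two copies of $N$. It contains $\Gamma$ as a cocompact lattice, so it is unimodular, and $S/N_\R=\Z^k$. It is the disjoint union of the sets $g\Omega$, $g\in\Gamma$. We normalize Haar measure so that $\Omega$ has volume one. The formula $\iota f(gz)=f(g)$, for $z\in\Omega$, defines an equivariant isometry $\iota\colon\ell^2(\Gamma)\to L^2(S)$.

For $z\in\Omega$ and $g\in S$ write $zg=\gamma(z,g)\,(z\cdot g)$, with $\gamma(z,g)\in\Gamma$ and $z\cdot g\in\Omega$. Then
\begin{equation}\label{e:induce}
 \|R_g\iota f-\iota f\|^2=\int_\Omega\|R_{\gamma(z,g)}f-f\|^2\,dz.
\end{equation}
For $g$ in a compact set, $\gamma(z,g)$ takes finitely many values, so this is at most $C\cE_\mu(f)$. Along $Q$ we need the following sharp version.

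\begin{lemma}[Passage to the Lie group]\label{l:transfer}
For every $\epsilon\in(0,1)$ there is a finitely supported symmetric measure $\nu$ on $Q$ such that $\sigma_\nu\ge(1-\epsilon)\sigma_\mu$ and
\begin{equation*}
 \frac12\sum_q\nu(q)\|R_q\iota f-\iota f\|^2\le(1+\epsilon)\cE_\mu(f)\qquad\text{for all }f\in\ell^2(\Gamma).
\end{equation*}
\end{lemma}

Let $s>0$. Call a finite sequence $(a_j)$ in $V$ \emph{$s$-rich} if one of the following holds:
\begin{enumerate}
\item[(i)] $\Phi_1(y)>s$, where $y_\alpha=\max_j\alpha(a_j)$;
\item[(ii)] the sequence can be cut into $2n^2$ consecutive non-empty blocks so that $\Phi(y)>s$, where $y_\alpha$ is the smallest, over all blocks, of the maximum of $\alpha(a_j)$ on the block.
\end{enumerate}
This condition is open, and is preserved when points are inserted. A continuous path is $s$-rich if its values at some increasing sequence of times are.

\begin{lemma}[Spreading in the fiber]\label{l:spread}
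Fix $s$ and $r$. Let $q_1,\dots,q_r\in Q$ have word length at most $L^3$, and suppose $(\bar q_j/L)$ is $s$-rich. Let the $Y_j$ be independent and uniform in the unit ball of $\fn$. Then the law of $\prod_j\exp(\Ad(q_j)Y_j)$ is the sum of a measure with density at most $L^Ce^{-sL}$ and a measure of mass $o(1)$. This holds as $L\to\infty$, uniformly in the $q_j$.
\end{lemma}

\begin{lemma}[Brownian paths are rich]\label{l:rich}
Let $W$ be Brownian motion in $V$, started at $0$, with $\mathbb E\,\alpha(W_t)^2=2t\sigma_\nu(\alpha)$. If $\lambda'<\Lambda_\nu/s^2$, then for arbitrarily large $K$
\begin{equation*}
 \mathbb P\bigl(W|_{[0,K]}\text{ is not $s$-rich}\bigr)\le e^{-\lambda'K}.
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:upper}]
Fix $s<\sqrt{\Lambda_\mu}$, and choose $\epsilon$ with $(1-\epsilon)\Lambda_\mu/s^2>1+3\epsilon$. Take $\nu$ from Lemma~\ref{l:transfer}. By Lemma~\ref{l:rich} there is a $K$ for which $W|_{[0,K]}$ fails to be $s$-rich with probability less than $\beta/4$, where $\beta=e^{-(1+2\epsilon)K}$. Sample this path at the times of an independent Poisson process of intensity $\varrho$. If $\varrho$ and then $r_0$ are large enough, the sample is $s$-rich and has at most $r_0$ points, except with probability less than $\beta/3$. All these constants are independent of $L$.

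Consider the walk on $S$ that is multiplied on the right by $q$ at rate $\nu(q)$, and by $\exp(Y)$ at rate $\varrho/L^2$, with $Y$ uniform in the unit ball. By Lemma~\ref{l:transfer} and~\eqref{e:induce}, its Dirichlet form satisfies $\cE'(\iota f)\le(1+2\epsilon)\cE_\mu(f)$ for large $L$.

At time $KL^2$ this walk is at $\prod_j\exp(\Ad(q_j)Y_j)\cdot q$. Here $q_j$ is the product of the $\nu$-jumps made before the $j$-th jump of the second kind, and $q$ is the product of all $\nu$-jumps. With probability tending to one, $|q_j|\le L^3$ for all $j$. By the central limit theorem, $(\bar q_j/L)$ converges in law to the Poisson sample of $W$. So for large $L$, Lemma~\ref{l:spread} splits the law of the walk as $\pi_1+\pi_2$, where $\pi_1$ has density at most $L^Ce^{-sL}$ and $\pi_2$ has mass at most $\beta/2$.

Let $\mathcal V\subseteq\ell^2(\Gamma)$ be the spectral subspace for $[0,L^{-2}]$, and let $T_i=\int R_g\,d\pi_i(g)$. For $F\in\iota\mathcal V$, Jensen's inequality gives $\langle F,(T_1+T_2)F\rangle\ge\beta\|F\|^2$. As $\|T_2\|\le\beta/2$, we get $\|T_1F\|\ge\beta\|F\|/2$. Taking von Neumann traces,
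\begin{equation*}
 \frac{\beta^2}4\cN_\mu(L^{-2})\le\operatorname{tr}_\Gamma(T_1^*T_1)=\|\pi_1\|_{L^2(S)}^2\le L^Ce^{-sL}.\qedhere
\end{equation*}
\end{proof}

\subsection{Passage to the Lie Group (Proof of Lemma~\ref{l:transfer}).}\label{s:transfer}

We induce cocycles from $\Gamma$ to $S$, as in Shalom~\cite{Sha04}. The first step is a Mautner type argument, related to the vanishing theorems of Delorme~\cite{Del77} and Cornulier--Tessera~\cite{CT20}. Call $q\in Q$ \emph{regular} if $\chi(\bar q)\ne1$ for each non-trivial character $\chi$ occurring in $\fn\otimes\C$.

\begin{lemma}\label{l:drift}
Let $\pi$ be a continuous orthogonal representation of $S$ on a real Hilbert space $\cH$. Let $b\colon S\to\cH$ be continuous, with $b(gg')=b(g)+\pi(g)b(g')$. If $q$ is regular, then $b(q^j)/j$ converges to the projection of $b(q)$ onto the $S$-invariant vectors.
\end{lemma}

\begin{proof}
By the mean ergodic theorem, as $j\to\pm\infty$ the vector $b(q^j)/j$ converges to the projection $v$ of $b(q)$ onto the $q$-invariant vectors. It suffices to show that $v$ is $S$-invariant. Expanding $b(gq^j)$ in two ways gives
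\begin{equation*}
 b(g)+\pi(g)b(q^j)=b(q^j)+\pi(q^j)b(q^{-j}gq^j).
\end{equation*}
Hence $g$ fixes $v$ whenever $q^{-j}gq^j$ stays bounded as $j\to+\infty$ or as $j\to-\infty$.

We prove the claim for all quotients of $S$ by connected normal subgroups of $N_\R$, by induction on dimension. In dimension zero the group is abelian, and we are done. Otherwise, let $\mathfrak a$ be a minimal non-zero invariant subspace of the Lie algebra. The group $N_\R$ acts unipotently on $\mathfrak a$, hence trivially by minimality. So $\mathfrak a$ is a central copy of $\R$ or $\C$, on which $S$ acts by one of the characters $\chi$. By the previous paragraph, $v$ is fixed by the normal subgroup $\exp\mathfrak a$. After projecting $b$ onto its fixed vectors, we may assume that this subgroup acts trivially on $\cH$.

Now $b\circ\exp$ is a linear, $S$-equivariant map on $\mathfrak a$. Its image $\cH_1$ is zero or a copy of $\mathfrak a$. The component of $v$ in $\cH_1$ is fixed by $q$. By regularity it vanishes unless $\chi$ is trivial, so in either case it is $S$-invariant. The component of $b$ in $\cH_1^\perp$ factors through the quotient by $\exp\mathfrak a$, and the induction hypothesis applies to it.
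\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:transfer}]
The images of the non-regular elements lie in finitely many proper subspaces of $V$. So regular directions are dense, and there is a finitely supported symmetric measure $\nu_0$ on regular elements with $(1-\epsilon)\sigma_\mu\le\sigma_{\nu_0}\le\sigma_\mu$. Let $\nu_j$ be $4^{-j}$ times the image of $\nu_0$ under $q\mapsto q^{2^j}$. Then $\sigma_{\nu_j}=\sigma_{\nu_0}$. By the triangle inequality,
\begin{equation*}
 e_j(f)=\frac12\sum_q\nu_j(q)\|R_q\iota f-\iota f\|^2
\end{equation*}
is non-increasing in $j$. We claim that some $\nu_j$ has the required property.

If not, there are real functions $f_j$ with $\cE_\mu(f_j)=1$ and $e_i(f_j)>1+\epsilon$ for all $i\le j$. Along a subsequence, the functions $g\mapsto\|R_gf_j-f_j\|^2$ converge pointwise on $\Gamma$. The limit is conditionally negative definite. So it equals $\|b(g)\|^2$ for a cocycle $b$ of an orthogonal representation $(\pi,\cH)$ of $\Gamma$, and $\frac12\sum\mu(g)\|b(g)\|^2=1$.

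On $L^2(\Omega;\cH)$ consider the induced representation and its continuous cocycle
\begin{equation*}
 (\tilde\pi(g)F)(z)=\pi(\gamma(z,g))F(z\cdot g),\qquad\tilde b(g)(z)=b(\gamma(z,g)).
\end{equation*}
Passing to the limit in~\eqref{e:induce} gives
\begin{equation}\label{e:contra}
 \frac12\sum_q\nu_0(q)\,4^{-i}\|\tilde b(q^{2^i})\|^2\ge1+\epsilon\qquad\text{for all }i.
\end{equation}

The invariant vectors of $\tilde\pi$ are the constant functions with values in $\cH^\Gamma$. The projection of $b$ to $\cH^\Gamma$ is a homomorphism. By (b) it has the form $g\mapsto b_0(\bar g)$, with $b_0$ linear on $V$. Since $\gamma(z,q)$ and $q$ have the same image in $V$, the invariant part of $\tilde b(q)$ is $b_0(\bar q)$. By Lemma~\ref{l:drift}, the left side of~\eqref{e:contra} tends to
\begin{equation*}
 \frac12\sum_q\nu_0(q)\|b_0(\bar q)\|^2\le\frac12\sum_g\mu(g)\|b_0(\bar g)\|^2\le1.
\end{equation*}
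Here we applied $\sigma_{\nu_0}\le\sigma_\mu$ to each coordinate of $b_0$. This contradicts~\eqref{e:contra}.
\end{proof}

\subsection{Spreading in the Fiber (Proof of Lemma~\ref{l:spread}).}

The maximum over bases of brackets arises here as it does in the volume estimates of Nagel, Stein and Wainger~\cite{NSW85}.

\begin{proof}[Proof of Lemma~\ref{l:spread}]
In exponential coordinates Haar measure is Lebesgue measure, and $\Theta(Y)=\prod_j\exp(\Ad(q_j)Y_j)$ is a polynomial map $\fn^r\to\fn$ of bounded degree. We claim that some $n\times n$ minor $P$ of $d\Theta$ satisfies
\begin{equation}\label{e:minor}
 \sup_{|Y_j|\le1}|P(Y)|\ge L^{-C}e^{sL}.
\end{equation}
This suffices. Indeed, the degree and the number of variables are bounded, so the set where $|P|<L^{-1}\sup|P|$ has measure $o(1)$, uniformly in $P$. On the complement, fix all coordinates except the $n$ that define the minor. By B\'ezout's theorem, each point then has a bounded number of non-degenerate preimages. The change of variables formula bounds the density of the image measure by $CL/\sup|P|$.

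To prove~\eqref{e:minor} we trivialize the tangent bundle of $N_\R$ by right translations, which does not change determinants. By the Cauchy--Binet formula, it is enough to find a point $Y$, and $n$ tangent vectors of norm at most one, whose images have determinant at least $L^{-C}e^{sL}$.

Let $y$ be as in the definition of richness, and put $\rho_\alpha=L^{-C}e^{Ly_\alpha}$. Say that the index $j$ \emph{serves} $\alpha$ if $\alpha(\bar q_j)\ge Ly_\alpha$. In that case~\eqref{e:weights}, applied to $q_j^{-1}$, shows that the image of the unit ball under $\Ad(q_j)$ contains $tX$ whenever $X\in\mathcal X\cap\fn_\alpha$ and $|t|\le\rho_\alpha$.

In case (i) every weight is served by some index. At $Y=0$ we therefore obtain all the vectors $\rho_\alpha X$, whose determinant is at least $L^{-C}e^{L\Phi_1(y)}$.

In case (ii) every weight is served in each block. Let $Z_1,\dots,Z_n$ attain the maximum defining $\Phi(y)$, and reserve $2n$ consecutive blocks for each $Z_i$. If $Z_i=[X_1,[\dots,X_l]]$, choose one index from each of $2l-1$ of these blocks, serving in turn $\alpha_1,\dots,\alpha_l,\dots,\alpha_1$. Make the corresponding factors of $\Theta$ equal to
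\begin{equation*}
 e^{t_1X_1},\ \dots,\ e^{t_{l-1}X_{l-1}},\ 1,\ e^{-t_{l-1}X_{l-1}},\ \dots,\ e^{-t_1X_1},\qquad|t_p|\le\rho_{\alpha_p},
\end{equation*}
using separate parameters for each $i$. Set all other factors equal to $1$. Each group of factors has product $1$. So differentiating the middle factor of the $i$-th group produces the vector
\begin{equation*}
 \rho_{\alpha_l}\Ad(e^{t_1X_1}\cdots e^{t_{l-1}X_{l-1}})X_l.
\end{equation*}
In this vector the coefficient of $t_1\cdots t_{l-1}$ is $\rho_{\alpha_l}Z_i$. The determinant of the $n$ vectors is a polynomial of bounded degree in the rescaled parameters $t_p/\rho_{\alpha_p}\in[-1,1]$. The coefficient of the product of all these parameters has modulus at least $L^{-C}e^{L\Phi(y)}|\det(Z_1,\dots,Z_n)|$. The supremum of such a polynomial controls its coefficients, and~\eqref{e:minor} follows.
\end{proof}

\subsection{Richness of Brownian Paths (Proof of Lemma~\ref{l:rich}).}\label{s:rich}

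\begin{proof}[Proof of Lemma~\ref{l:rich}]
Choose $\delta>0$ with $\lambda'':=\Lambda_\nu/(s+n^2\delta)^2>\lambda'$. Let $K=jT$, and cut $[0,K]$ into $j$ intervals of length $T\ge1$. The \emph{type} of an interval is the vector $y\in(\delta\Z)^{\cW}$ with $y_\alpha-\delta\le\max\alpha(W)<y_\alpha$, the maximum being taken over that interval. During an interval of type $y$, the path stays in $D_y$.

Suppose the path is not rich. Since $W_0=0$, the failure of (i) gives $\alpha(W)\le s$ for all weights, and then $|\alpha(W)|\le ns$ by~\eqref{e:weights}. So the types lie in a finite set, whose cardinality $n_\delta$ is independent of $j$ and $T$. If a type $y$ occurs at least $2n^2$ times, the failure of (ii) gives $\Phi(y)\le s+n^2\delta$, and hence $\lambda(y)\ge\lambda''$. Thus $\lambda(y)\ge\lambda''$ for all but at most $2n^2n_\delta$ intervals.

Each $D_y$ is the preimage of a bounded polytope in $V/\bigcap_\alpha\ker\alpha$. From any starting point, the probability of staying in it for time $T$ is therefore at most $C_\delta e^{-T\lambda(y)}$. For large $T$, the Markov property bounds the probability that the path is not rich by
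\begin{equation*}
 n_\delta^{\,j}\bigl(C_\delta e^{-T\lambda''}\bigr)^{j-2n^2n_\delta}.
\end{equation*}
This is at most $e^{-\lambda'jT}$ if first $T$ and then $j$ are large.
\end{proof}

\section{Proof of the Exact Asymptotics (Theorem~\ref{t:exact}).}\label{s:pfexact}

We use the notation of Section~\ref{s:exact}, and that of Section~\ref{s:spectral} with $\Gamma=G$. We prove the theorem in Section~\ref{s:count} from a description of the low eigenvalues of $\cE^\theta$ (Lemma~\ref{l:eigen}). That description is established in Sections~\ref{s:slab}--\ref{s:eigen}.

\subsection{Windows.}

The form $\cE^\theta$ depends only on $\theta\in\mathbb T^d=\R^d/\Z^d$, up to multiplying $f$ by a function of modulus one. Fourier transform in $\Z^d$ identifies $\cE$ with the direct integral of these forms. We regard Haar measure on $\mathbb T^d$ as a probability $\mathbb P$.

Choose norms on $E^u$ and $E^s$ for which $B^{-1}$ and $B$, respectively, are strict contractions. Let $\cU=\cU^u+\cU^s$ be a sum of open balls centered at $0$, so small that $2\cU\cup2B\cU$ injects into $\mathbb T^d$. Call $j\in\Z$ \emph{open} if $B^j\theta\in\cU+\Z^d$, and \emph{closed} otherwise. A \emph{window} is a maximal run of open integers, and its length is its cardinality.

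By induction on $\ell$, the integers $0,\dots,\ell-1$ are all open exactly when $\theta$ has a representative $v+w$ with $v\in B^{1-\ell}\cU^u$ and $w\in\cU^s$. This has probability $Ce^{-h\ell}$. They form a window exactly when
\begin{equation}\label{e:window}
 v\in B^{1-\ell}\cU^u\setminus B^{-\ell}\cU^u,\qquad w\in\cU^s\setminus B\cU^s.
\end{equation}
We then define the \emph{effective length} of the window to be $\ell_*=x_+(v)-x_-(w)$. For other windows it is defined by translation. Lemma~\ref{l:walls} below shows that $\ell_*=\ell+O(1)$.

For two given disjoint runs of lengths $\ell_1$ and $\ell_2$, we have
\begin{equation}\label{e:two}
 \mathbb P(\text{both runs are open})\le Ce^{-h(\ell_1+\ell_2)}.
\end{equation}
To see this, condition on the earlier run being open. At its last site, the unstable coordinate is uniform in $\cU^u$ given the stable one. Suppose the later run begins $j$ steps afterwards. The convex set $B^j\cU^u$ has volume $Ce^{hj}$, and is covered by $Ce^{hj}$ translates of $\cU^u$. Two points of one translate, for both of which the later run is open, differ by an element of $2B^{1-\ell_2}\cU^u$. This gives~\eqref{e:two}.

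Fix an integer $R$ so that every slab with integer endpoints and width at least $R$ is connected, and its loops generate the deck group $\Z^d$. Such an $R$ exists. Indeed, testing the equation for $\xi$ on a component of a slab shows that the component meets both end levels. It thus meets a middle level, and any two points of that level can be joined by a path of bounded length.

Let $n_\theta(b,L)$ be the number of eigenvalues of $\cE^\theta$ not exceeding $\pi^2\sigma/L^2$, on functions supported in the slab $[0,b]$. Call a window \emph{relevant} if it meets $[-R,b+R]$. We assume below that all windows are finite, which holds almost surely.

\begin{lemma}[Eigenvalues and windows]\label{l:eigen}
There is a constant $C_0$ such that the following hold for every $\epsilon\in(0,1)$ and all sufficiently large $L$, uniformly in $b$.
\begin{enumerate}
\item If all relevant windows have length less than $L-C_0$, then $n_\theta(b,L)=0$.
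\item Suppose one relevant window has length in $[L-C_0,3L/2]$, and all the others have length less than $L^{1/4}$. Then $n_\theta(b,L)\le1$. Moreover, $n_\theta(b,L)=0$ unless the long window has $\ell_*\ge L-\epsilon$.
\item Fix a run of length at most $3L/2$ inside $[L,b-L]$, and condition on its being a window. Outside an event of conditional probability $\epsilon$, if $\ell_*\ge L+\epsilon$ then $n_\theta(b,L)\ge1$.
\end{enumerate}
\end{lemma}

\subsection{Proof of Theorem~\ref{t:exact}.}\label{s:count}

Define
\begin{equation*}
 \Psi(L)=\int_{\cU^s\setminus B\cU^s}\int_{E^u}1_{\{x_+(v)-x_-(w)\ge L\}}\,dv\,dw.
\end{equation*}
By~\eqref{e:window}, for large $L$ this is the probability that a window with $\ell_*\ge L$ starts at a given site. The substitution $v\mapsto Bv$ shows that $e^{hL}\Psi(L)$ is periodic with period one. It is bounded above and away from zero. Decomposing $E^u$ into fundamental domains for $B$ gives
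\begin{equation}\label{e:mean}
 \int_0^1e^{hL}\Psi(L)\,dL=\kappa/h.
\end{equation}
We claim that for every $\epsilon\in(0,1)$ and all large $L$,
\begin{equation}\label{e:ids}
 (1-C\epsilon)\Psi(L+\epsilon)\le\cN(\pi^2\sigma/L^2)\le(1+\epsilon)\Psi(L-2\epsilon).
\end{equation}

Let $b=\lfloor L^3\rfloor$ and $b'=\lfloor L^2\rfloor$. We use the variational principle for the index $b$ subgroup $\Z^d\rtimes b\Z$. Functions vanishing on the levels $\xi\in b\Z$ give a lower bound for $\cN$. For an upper bound, choose cutoffs $\varphi_j=\varphi(\xi-jb)$ with $\sum\varphi_j^2=1$, where $\varphi$ is supported in $[0,b+b']$ and $|\varphi'|\le C/b'$. The map $f\mapsto(\varphi_jf)_j$ is an equivariant isometry, and increases energy by at most $CL^{-4}\|f\|^2$. Hence
\begin{equation}\label{e:boxes}
 \frac1b\,\mathbb E\,n_\theta(b,L)\le\cN(\pi^2\sigma/L^2)\le\frac1b\,\mathbb E\,n_\theta(b+b',L'),\qquad L'=L-C/L.
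\end{equation}

Cutting into slabs of bounded width with Neumann conditions shows that the count on the right is always at most $Cb$. By~\eqref{e:two}, the probability that neither (1) nor (2) of Lemma~\ref{l:eigen} applies to it is at most
\begin{equation*}
 Cbe^{-3hL/2}+Cb^2e^{-h(L+L^{1/4})}.
\end{equation*}
This event therefore contributes $o(e^{-hL})$. The rest of the right side of~\eqref{e:boxes} is at most $b^{-1}(b+b'+CL)\Psi(L'-\epsilon)$. This proves the upper bound in~\eqref{e:ids}.

For the lower bound, consider the windows with $\ell_*\ge L+\epsilon$ to which (3) applies, excluding the exceptional events. Their expected number is at least $(1-C\epsilon)b\Psi(L+\epsilon)$. By~\eqref{e:two}, the expected number of pairs of them is $O(b^2e^{-2hL})$. Bonferroni's inequality completes the proof of~\eqref{e:ids}.

Finally,
\begin{equation*}
 Z(t)=\int_0^\infty\frac{2\pi^2\sigma t}{L^3}\,e^{-\pi^2\sigma t/L^2}\,\cN(\pi^2\sigma/L^2)\,dL.
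\end{equation*}
Bounded values of $L$ contribute $O(e^{-ct})$. The function $hL+\pi^2\sigma t/L^2$ is minimal at $L_t=(2\pi^2\sigma t/h)^{1/3}$, where it equals $3hL_t/2$ and has second derivative $3h/L_t$. So the integral concentrates on a range of width comparable to $\sqrt{L_t}$, on which $2\pi^2\sigma t/L^3\sim h$. This width tends to infinity, so the periodic factor $e^{hL}\Psi(L)$ may be replaced by its mean~\eqref{e:mean}. Laplace's method, followed by $\epsilon\to0$, gives
\begin{equation*}
 Z(t)\sim\kappa\Bigl(\frac{2\pi L_t}{3h}\Bigr)^{1/2}e^{-3hL_t/2}.
\end{equation*}
The theorem now follows from Lemma~\ref{l:ratio}.\qed

\subsection{Inequalities on Slabs.}\label{s:slab}

From now on slabs have integer endpoints, and $\|\cdot\|_I$ is the norm of $L^2(I,m)$. The equation for $\xi$ implies that $\xi$ pushes $|d\xi|^2dm$ forward to $\sigma\,ds$, and that
\begin{equation}\label{e:flux}
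 \int_{[p,q]}\langle df,d\xi\rangle\,dm=\sigma\bigl(u_q(f)-u_p(f)\bigr).
\end{equation}
On a slab $I$ of width $R$, the Poincar\'e inequality gives
\begin{equation}\label{e:poincare}
 \|f-u_j(f)\|_I^2\le C\cE^0_I(f),\qquad j\in I\cap\Z.
\end{equation}

Say that $I$ \emph{contains a barrier} if it contains $[j-R,j+R]$ for some closed $j$. In that case
\begin{equation}\label{e:barrier}
 u_p(|f|)^2\le C|I|\,\cE_I^\theta(f)\quad(p\in I\cap\Z),\qquad\|f\|_I^2\le C|I|^2\cE^\theta_I(f).
\end{equation}
To prove this, take $j=0$. The form $\cE^\theta_{[-R,R]}$ has a non-trivial kernel only when $\theta\in\Z^d$. Its lowest eigenvalue is continuous in $\theta$, so it is bounded away from zero on $\mathbb T^d\setminus\cU$. This controls $f$ on $[-R,R]$. Now apply~\eqref{e:flux} and~\eqref{e:poincare} to $|f|$, using the diamagnetic inequality $|d|f||\le|df+ia_\theta f|$.

\begin{lemma}\label{l:slab}
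Let $q-p\ge R$ and $r,r'>0$, and put $D=q-p+r+r'$. Then
\begin{equation*}
 \|f\|^2_{[p,q]}\le\Bigl(\frac{D^2}{\pi^2\sigma}+C(1+r+r')\Bigr)\Bigl(\cE^0_{[p,q]}(f)+\frac{\sigma|u_p(f)|^2}r+\frac{\sigma|u_q(f)|^2}{r'}\Bigr).
\end{equation*}
On a subspace of codimension one, $D$ may be replaced by $D/2$.
\end{lemma}

\begin{proof}
Let $U$ be the piecewise linear function on $[p-r,q+r']$ that vanishes at both ends and equals $u_j(f)$ at each integer $j\in[p,q]$. Put $g=f-U\circ\xi$ on the slab, so that every $u_j(g)$ vanishes. By~\eqref{e:flux}, the last factor in the lemma equals $\sigma\int|U'|^2+\cE^0_{[p,q]}(g)$. By~\eqref{e:poincare}, $\|g\|^2_{[p,q]}\le C\cE^0_{[p,q]}(g)$.

The image of $m$ under $\xi$ is periodic, with mass one per period, and $|U|^2$ is convex on each unit interval. Therefore
\begin{align*}
 \|U\circ\xi\|^2_{[p,q]}\le\sum_{j=p}^q|U(j)|^2
 &\le\int|U|^2+\frac16\int|U'|^2+\frac{|U(p)|^2+|U(q)|^2}2\\
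 &\le\Bigl(\frac{D^2}{\pi^2}+1+r+r'\Bigr)\int|U'|^2.
\end{align*}
The triangle and Cauchy--Schwarz inequalities combine these two bounds into the stated one. For the last assertion, require $U$ to be orthogonal to the first Dirichlet eigenfunction of its interval.
\end{proof}

\subsection{The Position of the Walls.}

We treat $x_+$; the statements for $x_-$ follow by reversing the cylinder. For $v\in E^u\setminus\{0\}$ put
\begin{equation*}
 \cJ_p(f)=p+2\re u_p(f)-\sigma^{-1}\cE^v_{[p,\infty)}(f).
\end{equation*}
Let $\overline x_p$ be the supremum of $\cJ_p$ over functions with bounded support. Let $\underline x_p\le\overline x_p$ be the supremum over those that are also constant on $\{\xi=p\}$. Optimizing over scalar multiples shows that $\overline x_p$ is the quantity inside the first limit in~\eqref{e:walls}.

\begin{lemma}\label{l:walls}
As $p\to-\infty$, both $\overline x_p$ and $\underline x_p$ converge to the same bounded function $x_+(v)$, uniformly for $v\in B\cU^u\setminus\cU^u$.
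\end{lemma}

\begin{proof}
For such $v$ the site $0$ is closed, and $|a_v|\le Ce^{c\xi}$ on $\{\xi\le0\}$. Let $2p\le p'<p\le-R$. By~\eqref{e:flux},
\begin{equation}\label{e:Jshift}
 \cJ_{p'}(f)=\cJ_p(f)-\sigma^{-1}\cE^0_{[p',p]}(f+\xi)+O(e^{cp})\bigl(\cE^0_{[p',p]}(f)+\|f\|^2_{[p',p]}\bigr).
\end{equation}
By~\eqref{e:barrier}, the suprema are finite, and functions that nearly attain them have energy $O(|p|)$ and squared norm $O(|p|^3)$ to the left of $0$. So in each use of~\eqref{e:Jshift} below the error is $O(e^{cp})$, after decreasing $c$.

First,~\eqref{e:Jshift} gives $\overline x_{p'}\le\overline x_p+Ce^{cp}$. Next, a competitor for $\underline x_p$ can be extended so that $f+\xi$ is constant on $[p',p]$. This gives $\underline x_{p'}\ge\underline x_p-Ce^{cp}$. Iterating, for all $p'<p\le-R$ we have
\begin{equation}\label{e:nested}
 \underline x_p-Ce^{cp}\le\underline x_{p'}\le\overline x_{p'}\le\overline x_p+Ce^{cp}.
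\end{equation}
In particular, both sequences are uniformly bounded.

It remains to show that $\overline x_{2p}-\underline x_{2p}\to0$ uniformly. Choose $f$ with $\cJ_{2p}(f)\ge\overline x_{2p}-1/|p|$. By~\eqref{e:Jshift} and~\eqref{e:nested}, $\cE^0_{[2p,p]}(f+\xi)\le C$. Hence some slab $I=[j,j+R]\subseteq[2p,p]$ has $\cE^0_I(f+\xi)\le C/|p|$. Let $\varphi(\xi)$ be a cutoff equal to $1$ to the left of $I$ and to $0$ to its right, and put
\begin{equation*}
 \tilde f=f-\varphi(\xi)\bigl(f+\xi-u_j(f+\xi)\bigr).
\end{equation*}
This function is constant on $\{\xi=2p\}$ and agrees with $f$ on $\{\xi\ge p\}$. By~\eqref{e:poincare},
\begin{equation*}
 \cE^0_{[2p,p]}(\tilde f+\xi)\le\cE^0_{[2p,p]}(f+\xi)+C/|p|.
\end{equation*}
Applying~\eqref{e:Jshift} to $f$ and $\tilde f$ gives $\underline x_{2p}\ge\overline x_{2p}-C/|p|$.
\end{proof}

\subsection{Eigenvalues and Windows (Proof of Lemma~\ref{l:eigen}).}\label{s:eigen}

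\begin{proof}[Proof of (1)]
Let $f$ be supported in $[0,b]$. Let $Y$ be the union of the slabs $[j-3R,j+3R]$ with $j$ closed, together with all gaps of width less than $R$ between them. Its complement is a union of slabs $[p,q]$, each inside a window. Apply~\eqref{e:barrier} on subslabs of $Y$ with bounded width and bounded overlap. This gives
\begin{equation*}
 \|f\|_Y^2+\sum_{[p,q]}\bigl(u_p(|f|)^2+u_q(|f|)^2\bigr)\le C_1\cE^\theta_Y(f).
\end{equation*}
Now apply Lemma~\ref{l:slab} to $|f|$, with $r=r'=\sigma C_1$, on each $[p,q]$ that meets the support of $f$. If all relevant windows have length at most $\ell$, summing gives
\begin{equation*}
 \|f\|^2\le\frac{(\ell+C)^2}{\pi^2\sigma}\,\cE^\theta(f).
\end{equation*}
This proves (1).
\end{proof}

For the other two parts, translate so that the window is $\{0,\dots,\ell-1\}$, and take $\theta=v+w$ as in~\eqref{e:window}. Write $x_+=x_+(v)=\ell+O(1)$ and $x_-=x_-(w)=O(1)$. We have
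\begin{equation}\label{e:decay}
 |a_v|\le Ce^{-c(\ell-\xi)}\text{ on }\{\xi\le\ell\},\qquad|a_w|\le Ce^{-c\xi}\text{ on }\{\xi\ge0\}.
\end{equation}

\begin{proof}[Proof of (2)]
Let $f$ be supported in the translated box. Put $p=\lfloor L^{1/4}\rfloor$, $q=\ell-p$, and
\begin{equation*}
 \cE^*(f)=\cE^w_{(-\infty,p]}(f)+\cE^0_{[p,q]}(f)+\cE^v_{[q,\infty)}(f).
\end{equation*}
By~\eqref{e:decay}, $\cE^*(f)^{1/2}\le\cE^\theta(f)^{1/2}+L^{-10}\|f\|$. By Lemma~\ref{l:walls}, the two outer terms of $\cE^*(f)$ are at least $\sigma|u_p(f)|^2/r$ and $\sigma|u_q(f)|^2/r'$, where
\begin{equation*}
 r=p-x_-+o(1),\qquad r'=x_+-q+o(1).
\end{equation*}
Lemma~\ref{l:slab} therefore gives
\begin{equation*}
 \|f\|^2_{[p,q]}\le\Bigl(\frac{(\ell_*+o(1))^2}{\pi^2\sigma}+CL^{1/4}\Bigr)\cE^*(f).
\end{equation*}
The rest of the box is covered, with bounded overlap, by slabs of width at most $CL^{1/4}$ that contain barriers. By~\eqref{e:barrier}, it contributes at most $CL^{1/2}\cE^\theta(f)$ to $\|f\|^2$. All the errors in these coefficients are $o(L)$, so
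\begin{equation*}
 \|f\|^2\le\frac{(\ell_*+o(1))^2}{\pi^2\sigma}\,\cE^\theta(f).
\end{equation*}
On a subspace of codimension one the same bound holds with $\ell_*/2\le3L/4+C$ in place of $\ell_*$. This proves (2).
\end{proof}

\begin{proof}[Proof of (3)]
Let $\delta>0$ be small. Put $q=\ell-p$, where $p$ is now a large integer depending only on $\delta$. By the convergence of $\underline x$ in Lemma~\ref{l:walls}, there are functions $f_+$ on $[q,\infty)$ and $f_-$ on $(-\infty,p]$, with bounded support and equal to $1$ on the levels $q$ and $p$ respectively, such that
\begin{equation*}
 \cE^v_{[q,\infty)}(f_+)\le\frac\sigma{x_+-q-\delta},\qquad\cE^w_{(-\infty,p]}(f_-)\le\frac\sigma{p-x_--\delta}.
\end{equation*}
By~\eqref{e:window}, the conditional law of $(B^\ell v,w)$ does not depend on $\ell$. So outside an event of conditional probability $\epsilon$, these functions can be chosen with support in $[-R',\ell+R']$, where $R'$ is independent of $\ell$ and $L$.

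Let $U(s)=(\ell_*/\pi)\sin(\pi(s-x_-)/\ell_*)$. Define $f$ to be $U\circ\xi$ on $[p,q]$, $U(q)f_+$ to the right of this slab, and $U(p)f_-$ to the left. For large $L$ it is supported in the box.

Since $f$ is real on $[p,q]$,
\begin{equation*}
 \cE^\theta_{[p,q]}(f)=\sigma\int_p^q|U'|^2+\int_{[p,q]}|a_\theta|^2f^2\,dm.
\end{equation*}
By~\eqref{e:decay}, the last term is at most $\delta$ if $p$ is large. As $0\le U(q)\le x_+-q$, the right end contributes at most
\begin{equation*}
 \sigma(x_+-q)+C\delta+o(1)=\sigma\int_q^{x_+}|U'|^2+C\delta+o(1).
\end{equation*}
Here the effect of $a_w$ is $o(1)$, by~\eqref{e:decay} and~\eqref{e:barrier}. The left end is treated in the same way. Hence $\cE^\theta(f)\le\sigma\ell_*/2+C\delta$ for large $L$.

The function $U^2$, extended by zero outside $[x_-,x_+]$, has bounded second derivative. So its sum over any translate of $\Z$ differs from its integral by $O(\ell_*)$. By the periodicity of $m$, it follows that $\|f\|^2\ge\ell_*^3/(2\pi^2)-O(\ell_*)$. Therefore
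\begin{equation*}
 \frac{\cE^\theta(f)}{\|f\|^2}\le\frac{\pi^2\sigma}{(\ell_*-C\delta)^2}.
\end{equation*}
Choosing $\delta$ with $C\delta\le\epsilon$ proves (3).
\end{proof}

\end{document}
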